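\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\jt}{\langle t\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Stabilization of Water Waves]{On the Stabilization of Water Waves by an Absorbing Beach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the irrotational water-wave system on $\T^d$, over a smooth bottom, damped by a surface pressure generated in an arbitrary nonempty open set. We show that small smooth data give rise to global solutions, which come to rest faster than any power of $t$ in every Sobolev norm. This holds in every dimension, with or without surface tension. With surface tension and the geometric control condition, which is automatic for a two-dimensional fluid, the decay is exponential. First, estimates at high frequency and a unique continuation property for the Dirichlet--Neumann operator give the decay of the linear flow. Next, we transfer this decay to the system linearized at a decaying wave, with a fixed loss of derivatives. Finally, we solve the nonlinear problem on the whole half-line $t\geq0$ by the Nash--Moser theorem.
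\end{abstract}

\maketitle

\section{Introduction}

Let $\T^d=(\R/2\pi\mathbb Z)^d$, $d\ge1$, and let an incompressible, inviscid and irrotational fluid occupy the region $-b(x)<y<\eta(x,t)$, where $b\in C^\infty(\T^d)$ is positive. In the formulation of Zakharov, Craig and Sulem, its motion under an external pressure $P$ is governed by
\begin{equation}\label{WW}
\left\{
\begin{aligned}
&\partial_t\eta=G(\eta)\psi,\\
&\partial_t\psi+g\eta-\sigma\dv\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}
+\frac12|\nabla\psi|^2-\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}=-P .
\end{aligned}\right.
\end{equation}
Here $g>0$ is the gravity and $\sigma\ge0$ is the surface tension. The velocity potential $\phi$ is harmonic, equals $\psi$ on the surface and has zero normal derivative on the bottom. The Dirichlet--Neumann operator is $G(\eta)\psi=(\partial_y\phi-\nabla\eta\cdot\nabla_x\phi)|_{y=\eta}$.

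The mean of $\eta$ is conserved, and we take it to be zero. Only $\nabla\psi$ has a physical meaning, so we read the second equation modulo functions of $t$ and give $\psi$ mean zero as well. The energy
\[
\mathcal H=\int_{\T^d}\Big(\frac12\psi G(\eta)\psi+\frac g2\eta^2+\sigma\big(\sqrt{1+|\nabla\eta|^2}-1\big)\Big)dx
\]
satisfies $d\mathcal H/dt=-\int P\,\partial_t\eta\,dx$.

When $P=0$ and $x\in\R^d$, small localized gravity waves in deep water disperse and exist for all time \cite{Wu,GMS,IP,AD}. On a torus there is no dispersive decay. There one knows long but finite lifespans, see for instance \cite{BD,BFP}, and special global solutions, such as quasi-periodic ones \cite{BBHM}. Global existence for small data is also known when viscosity acts in the whole fluid \cite{Beale}.

In wave tanks, real or numerical, waves are absorbed only in a small region, called the beach. Let $\chi\in C^\infty(\T^d)$ be real and not identically zero, and let $\omega=\{\chi\ne0\}$. We consider the feedback laws
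\begin{equation}\label{feedback}
P=\cD\,\partial_t\eta,\qquad \cD=\cB^*\cB,\qquad
\cB=\begin{cases}
\chi,&\text{if }\sigma>0,\\
\Lambda^{-1}\chi\ \text{ or }\ \chi\nabla\Delta^{-1},&\text{if }\sigma=0,
\end{cases}
\end{equation}
where $\Lambda=(1-\Delta)^{1/2}$ and $\Delta^{-1}$ is zero on constants. In each case $d\mathcal H/dt=-\|\cB\partial_t\eta\|_{L^2}^2$. The first law is the one studied in \cite{Al1}. For $d=1$ and even solutions, the last one is that of \cite{Al2}. For the first two, $P$ itself is supported in $\overline\omega$. We address the following question.

\medskip
\noindent\textbf{\emph{Stabilization Problem:}} Does every small smooth initial state generate a global solution of the closed-loop system \eqref{WW}--\eqref{feedback}, and does this solution return to rest as $t\to\infty$?
\medskip

The closest results are due to Alazard \cite{Al1,Al2}. For $d=1$ and a flat bottom he proved decay estimates for the energy, which are exponential when $\sigma>0$. They apply to solutions that are assumed to exist and to satisfy a priori bounds on the time interval considered. The energy does not control these bounds, so global existence does not follow. Alazard, Marzuola and Wang \cite{AMW} proved polynomial decay for linear models of damped gravity waves. Moon \cite{Moon} obtained a lifespan of order $1/\varepsilon$, for data of size $\varepsilon$, in a nonlinear model of the damped system. Local exact controllability in finite time, for $\sigma>0$, was proved by Alazard, Baldi and Han-Kwan \cite{ABH} when $d=1$, and by Zhu \cite{Zhu} in higher dimension under the geometric control condition. To our knowledge, global existence for small data with a localized damping has remained open in every dimension, both for $\sigma>0$ and for $\sigma=0$.

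We now state the main results. Write $U=(\eta,\psi)$ and $\jt=(1+t^2)^{1/2}$. Let $\cX$ be the Fr\'echet space of pairs of real smooth functions on $\T^d$ with mean zero. Throughout the paper $\gamma=1/18$.

\begin{thm}[Global existence and decay]\label{T1}
Let $d\ge1$, $g>0$, $\sigma\ge0$, $b$ and $\chi$ be given. There exist $\varepsilon>0$ and $\ell\in\mathbb N$ with the following property. For every $U_0\in\cX$ with $\|U_0\|_{H^\ell}\le\varepsilon$, the system \eqref{WW}--\eqref{feedback} has a unique solution $U\in C^1([0,\infty);\cX)$ with $U(0)=U_0$. For every integer $n\ge0$,
\begin{equation}\label{decay}
\|U(t)\|_{H^n}+\jt^{\gamma n}\|U(t)\|_{L^2}\le C_n\|U_0\|_{H^{n+\ell}},\qquad\text{for all }t\ge0 .
\end{equation}
In particular, every Sobolev norm of $U(t)$ decays faster than any power of $t$.
\end{thm}

No geometric hypothesis is made on $\omega$. If $b$, $\chi$ and $U_0$ are even in each variable, so is the solution, and the theorem then describes the tank $[0,\pi]^d$ with vertical walls.

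We say that $\omega$ satisfies the \emph{geometric control condition} \cite{BLR} if every geodesic of $\T^d$ meets $\omega$. For $d=1$ this is always the case.

\begin{thm}[Exponential stabilization]\label{T2}
Assume in addition that $\sigma>0$ and that $\omega$ satisfies the geometric control condition. There exist $\beta>0$ and $\ell'\in\mathbb N$ such that, for every integer $s\ge\ell'$, the solutions of Theorem \ref{T1} satisfy
\[
\|U(t)\|_{H^{s+1}\times H^{s+1/2}}\le\alpha_s\big(\|U_0\|_{H^{s+\ell'}}\big)\,e^{-\beta t}\,\|U_0\|_{H^{s+1}\times H^{s+1/2}},\qquad\text{for all }t\ge0,
\]
where $\alpha_s$ is a nondecreasing continuous function.
\end{thm}

Such an estimate is false for $\sigma=0$, see Remark \ref{sharp}. Both theorems involve a fixed loss of derivatives, and we have not tried to optimize $\ell$ or $\gamma$.

Our starting point is the method by which Panthee and Vielma Leal \cite{PV} stabilized the Benjamin equation, following \cite{DGL,LRZ,LR}. A commutator identity propagates compactness from $\omega$ to the whole torus, and the nonlocal term of the equation supplies the unique continuation. We use this scheme to estimate a resolvent, with the Dirichlet--Neumann operator in the role of the Hilbert transform. When the geometric control condition fails, a theorem of Connes replaces the propagation step. For damped waves, the passage from such an estimate to polynomial decay is in \cite{AL}.

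Since \eqref{WW} is quasilinear, the fixed point argument of \cite{PV} is not available. We use instead the form of the linearized system found by Lannes \cite{Lannes}, and we commute it with powers of its own \emph{damped} generator. This keeps all high norms bounded uniformly in time, so that even a slow linear decay with loss of derivatives suffices. The use of the Nash--Moser theorem in spaces of decaying functions goes back to Klainerman \cite{Kl}; see also \cite{HV}.

The paper is arranged as follows. Section \ref{S2} contains the preliminary material. Section \ref{S3} treats the propagation of compactness and the unique continuation, and Section \ref{S4} the stabilization of the linear system. The system linearized at a decaying wave is solved in Section \ref{S5}. The two theorems are proved in Section \ref{S6}. The Appendix contains the proofs of two standard lemmas.

\section{Preliminary Results}\label{S2}

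\subsection{Function spaces}
Let $\Pi$ be the projection on functions of mean zero, and let $H_0^s=\Pi H^s(\T^d)$. Put
\[
\kappa=0\ \text{ if }\sigma>0,\qquad \kappa=1\ \text{ if }\sigma=0,\qquad m=\tfrac32-\kappa .
\]
The operators $\cB$ and $\cB^*$ have order $-\kappa$. Moreover,
\begin{equation}\label{obsB}
\|\chi^2v\|_{H^{-\kappa}}\le C\|\cB v\|_{L^2},\qquad v\in H_0^0 .
\end{equation}
This is clear for the first two laws. For the last one it follows from $\chi^2v=\dv(\chi\cB v)-2\nabla\chi\cdot\cB v$.

We denote by $\|\cdot\|_s$ the norm of $X^s=H_0^{s+1-\kappa}\times H_0^{s+1/2}$. For $\mu\ge1$ and $s\ge0$ we set
\[
\Lambda_\mu=\Lambda+\mu,\qquad \|W\|_{s,\mu}=\|\Lambda_\mu^sW\|_0\simeq\|W\|_s+\mu^s\|W\|_0 .
\]
The parameter $\mu$ will record the size of the high derivatives of the coefficients. \emph{Constants never depend on $\mu$.} By Young's inequality, for $0\le s'<s$ and $\epsilon>0$,
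\begin{equation}\label{young}
\mu^{s-s'}\|W\|_{s',\mu}\le\epsilon\|W\|_{s,\mu}+C_\epsilon\,\mu^s\|W\|_0 .
\end{equation}

\subsection{The Dirichlet--Neumann operator}
Let $\Sigma=\T^d\times(-1,0)$, with vertical variable $z$. Let $A$ be a smooth symmetric matrix on $\overline\Sigma$ with $c\le A\le c^{-1}$, for some $c>0$. Consider the problem
\begin{equation}\label{BVP}
\dv(A\nabla\phi+J)=0\ \text{ in }\Sigma,\qquad \phi|_{z=0}=f,\qquad e_z\cdot(A\nabla\phi+J)|_{z=-1}=0 .
\end{equation}
Its \emph{flux} is $q=e_z\cdot(A\nabla\phi+J)|_{z=0}$. When $J=0$ we write $q=\cG(A)f$. Put $|v|_{k,\mu}=\sum_{j\le k}\mu^{k-j}\|v\|_{H^j(\Sigma)}$. The next lemma is proved in the Appendix.

\begin{lem}\label{elliptic}
If $\|A\|_{C^j}\le M\mu^j$ for $0\le j\le k$, then
\[
|\nabla\phi|_{k,\mu}+\|\Lambda_\mu^kq\|_{H^{-1/2}}\le C(k,c,M)\big(\|\Lambda_\mu^kf\|_{H^{1/2}}+|J|_{k,\mu}\big).
\]
\end{lem}

The difference of the solutions $\phi'$, $\phi$ for two matrices $A'$, $A$ solves \eqref{BVP} with $f=0$ and $J=(A'-A)\nabla\phi'$. Hence $\cG(A)f$ depends smoothly on $A$, and $\cG'(A)[\dot A]f$ is the flux of the problem with zero boundary value and $J=\dot A\nabla\phi$. Lemma \ref{elliptic} and interpolation give the following bounds. If $\|A\|_{C^j}\le M\mu^j$ and $\|\dot A\|_{C^j}\le\delta\mu^j$ for $j\le k$, then for real $0\le s\le k$
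\begin{equation}\label{Gbounds}
\|\Lambda_\mu^s\cG(A)f\|_{H^{-1/2}}\le C\|\Lambda_\mu^sf\|_{H^{1/2}},\qquad
\|\Lambda_\mu^s\cG'(A)[\dot A]f\|_{H^{-1/2}}\le C\delta\|\Lambda_\mu^sf\|_{H^{1/2}} .
\end{equation}

\begin{lem}\label{commG}
Let $V$ be a smooth vector field on $\T^d$, regarded also as a horizontal field on $\Sigma$, and let $Y=V\cdot\nabla$. Put $A_V=YA+(\dv V)A-(DV)A-A(DV)^T$. Then
\[
\cG(A)Y+Y^*\cG(A)=-\cG'(A)[A_V],\qquad [Y,\cG(A)]=\cG'(A)[A_V]-(\dv V)\cG(A).
\]
\end{lem}

\begin{proof}
The number $\int f\,\cG(A)f$ is the minimum of $\int_\Sigma A\nabla\phi\cdot\nabla\phi$ among the functions with trace $f$ at $z=0$. Let $\Theta_\tau$ be the flow of $V$ and let
\[
A_\tau=\det(D\Theta_\tau)\,(D\Theta_\tau)^{-1}(A\circ\Theta_\tau)(D\Theta_\tau)^{-T}.
\]
A change of variables shows that $\int(f\circ\Theta_\tau)\,\cG(A_\tau)(f\circ\Theta_\tau)$ does not depend on $\tau$. Differentiating at $\tau=0$ and polarizing gives the first identity. The second follows from $Y^*=-Y-\dv V$.
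\end{proof}

The change of variables $y=\varrho(x,z)=(1+z)\eta(x)+zb(x)$ gives
\[
G(\eta)=\cG(A(\eta)),\qquad
A(\eta)=\begin{pmatrix}\partial_z\varrho\,I&-\nabla_x\varrho\\-\nabla_x\varrho^T&(1+|\nabla_x\varrho|^2)/\partial_z\varrho\end{pmatrix}.
\]
The vertical and horizontal velocities at the surface are
\[
Z=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-Z\nabla\eta .
\]
The derivative of $G(\eta)\psi$ in the direction $(\dot\eta,\dot\psi)$ is given by the formula of Lannes \cite{Lannes},
\begin{equation}\label{shape}
G(\eta)(\dot\psi-Z\dot\eta)-\dv(V\dot\eta).
\end{equation}
Indeed, the variation of the potential is harmonic with trace $\dot\psi-Z\dot\eta$, and on the surface $\partial_y^2\phi-\nabla\eta\cdot\nabla_x\partial_y\phi=-\dv V$.

For the flat surface,
\begin{equation}\label{G0}
G_0:=G(0)=|D|+R,\qquad R:H^{-s}\to H^s\ \text{ for every }s .
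\end{equation}
To see this, subtract $e^{y|D|}\psi$ from the potential. The remainder vanishes at $y=0$, and its Neumann data on the bottom are a smoothing operator applied to $\psi$. The kernel of $G_0$ consists of the constants. By the Fredholm alternative, $G_0:H_0^{s+1}\to H_0^s$ is an isomorphism for all $s$.

\subsection{Tame estimates}
We write the closed-loop system as $\partial_tU=F(U)$, where $F$ includes the projection $\Pi$. There are $r\in\mathbb N$ and $\varepsilon_0>0$ such that, for $\|U\|_{H^r}\le\varepsilon_0$ and all integers $j,n\ge0$,
\begin{equation}\label{tameF}
\|D^jF(U)[h_1,\dots,h_j]\|_{H^n}\le C_{n,j}\Big(\|U\|_{H^{n+r}}\prod_i\|h_i\|_{H^r}+\sum_i\|h_i\|_{H^{n+r}}\prod_{l\ne i}\|h_l\|_{H^r}\Big).
\end{equation}
The same holds for the maps $U\mapsto Z$ and $U\mapsto V$.

Indeed, these maps vanish at $0$ and are composed of smooth pointwise functions, fixed linear operators of finite order, and $(A,f)\mapsto\cG(A)f$. Moser's inequalities handle the pointwise functions. The $j$-th derivative of $\phi$ in the directions $\dot A_1,\dots,\dot A_j$ solves \eqref{BVP} with zero boundary value and $J=\sum_i\dot A_i\nabla\phi_i$, where the $\phi_i$ are derivatives of order $j-1$. So one normalizes $\|\dot A_i\|_{C^0}=1$ and applies Lemma \ref{elliptic} repeatedly, with $\mu^k=1+\|A\|_{C^k}+\sum_i\|\dot A_i\|_{C^k}$.

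We use the terminology of Hamilton \cite{Ham}. A continuous map $\Phi$ between graded Fr\'echet spaces is \emph{tame} if, near each point, $\|\Phi(u)\|_n\le C_n(1+\|u\|_{n+p})$ for some fixed $p$ and all large $n$. It is \emph{smooth tame} if it is smooth and all its derivatives are tame. A space is tame if it is a tame direct summand of a space of exponentially decreasing sequences in a Banach space. The space $\cX$ is tame.

\begin{thm}[Nash--Moser, {\cite[Theorems II.3.1.1 and III.1.1.1]{Ham}}]\label{NM}
Let $\Phi$ be a smooth tame map from an open subset of a tame space to a tame space. Suppose that $D\Phi(u)$ is bijective for every $u$, and that $(u,k)\mapsto D\Phi(u)^{-1}k$ is continuous and tame. Then $\Phi$ is locally invertible, and its local inverses are smooth tame.
\end{thm}

For $j=0,1,2$, let $\cE_j$ be the space of $U\in C^j([0,\infty);\cX)$ for which all the norms
\[
\|U\|_{(n)}=\sup_{t\ge0}\sum_{i\le j}\big\|(\Lambda+\jt^\gamma)^n\partial_t^iU(t)\big\|_{L^2},\qquad n\ge0,
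\]
are finite. The value of $j$ in $\|\cdot\|_{(n)}$ will be that of the space to which the function belongs. Note that
\begin{equation}\label{trade}
\jt^{\gamma p}\|\partial_t^iU(t)\|_{H^n}\le\|U\|_{(n+p)},\qquad i\le j .
\end{equation}
The following lemma is also proved in the Appendix.

\begin{lem}\label{Etame}
The spaces $\cE_j$ are tame.
\end{lem}

\section{Propagation of Compactness and Unique Continuation Property}\label{S3}

In this section and the next one, functions are complex valued.

\begin{prop}[Propagation of Compactness]\label{propagation}
Assume the geometric control condition. Let $\lambda_n\to\infty$, and let $v_n$ be smooth and bounded in $L^2$. If $(|D|-\lambda_n)v_n\to0$ and $\chi^2v_n\to0$ in $L^2$, then $v_n\to0$ in $L^2$.
\end{prop}

\begin{proof}
Each Fourier coefficient of $v_n$ tends to zero, so $v_n\rightharpoonup0$. By \cite{Ger}, every subsequence has a further subsequence with a microlocal defect measure. This is a finite measure $\nu\ge0$ on $\T^d\times\mathbb S^{d-1}$ such that $(Tv_n,v_n)_{L^2}\to\int p\,d\nu$ for each classical pseudodifferential operator $T$ of order $0$ with principal symbol $p$. Now
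\[
([|D|,T]v_n,v_n)_{L^2}=(Tv_n,(|D|-\lambda_n)v_n)_{L^2}-(T(|D|-\lambda_n)v_n,v_n)_{L^2}\longrightarrow0 .
\]
Hence $\int\xi\cdot\nabla_xp\,d\nu=0$ for all $p$, and $\nu$ is invariant under the geodesic flow. It vanishes over $\omega$ because $\chi^2v_n\to0$. Every geodesic meets $\omega$, so $\nu=0$. Taking $T=I$ gives the result.
\end{proof}

For an arbitrary $\omega$ we use the theorem of Connes \cite{Connes}; see also \cite{BZ}. It states that for each nonempty open set $\omega'\subset\T^d$ there is $C$ such that $\|v\|_{L^2}\le C\|v\|_{L^2(\omega')}$ for all eigenfunctions $v$ of $\Delta$.

\begin{cor}\label{window}
Let $\lambda$ be large and $\rho=1/(8\lambda)$. If the spectrum of $v$ lies in $\{\,||\xi|-\lambda|\le\rho\}$, then
\begin{equation}\label{win}
\|v\|_{L^2}\le C\lambda^\kappa\|\chi^2v\|_{H^{-\kappa}} .
\end{equation}
Under the geometric control condition, the same holds with some $\rho\in(0,1]$ independent of $\lambda$.
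\end{cor}

\begin{proof}
We first claim that $\|v\|_{L^2}\le C\|\chi^2v\|_{L^2}$. If $\rho=1/(8\lambda)$, then $||\xi|^2-\lambda^2|<1/2$ on the spectrum of $v$. So $v$ is an eigenfunction, and the theorem of Connes applies. If the claim failed in the second case, there would be $\lambda_n\to\infty$, $\rho_n\to0$ and normalized $v_n$ contradicting Proposition \ref{propagation}. Finally,
\[
\|\chi^2v\|_{L^2}^2\le\|\chi^2v\|_{H^{-\kappa}}\|\chi^2v\|_{H^\kappa}\le C\lambda^\kappa\|\chi^2v\|_{H^{-\kappa}}\|v\|_{L^2}.\qedhere
\]
\end{proof}

\begin{prop}[Unique Continuation]\label{UCP}
If $w$ is smooth and $w=G_0w=0$ in $\omega$, then $w=0$.
\end{prop}

\begin{proof}
The potential with trace $w$ has zero Cauchy data on $\omega\times\{0\}$. Its extension by zero to $\omega\times[0,1)$ is therefore harmonic, hence analytic, on a connected open set. It vanishes on an open subset, so it vanishes identically.
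\end{proof}

\section{Stabilization of the Linear System}\label{S4}

Let $K_0=g-\sigma\Delta$. For $W=(\zeta,w)$, the linearization $\cA_0=DF(0)$ is
\[
\cA_0W=\big(G_0w,\ -K_0\zeta-\Pi\cD G_0w\big).
\]
Solving first for $w$ and then for $\zeta$, we see that $\cA_0:X^{s+m}\to X^s$ is an isomorphism for every $s\ge0$.

We regard $\cA_0$ as an operator in $X^0$ with domain $X^m$. For the equivalent inner product $(W,W')=\int(K_0\zeta\,\overline{\zeta'}+G_0w\,\overline{w'})$ we have
\begin{equation}\label{diss}
\operatorname{Re}(\cA_0W,W)=-\|\cB G_0w\|_{L^2}^2 .
\end{equation}
Thus $\cA_0$ is dissipative and has a compact inverse. It generates a contraction semigroup $S(t)$. Since $D(\cA_0^k)=X^{km}$, interpolation shows that $S(t)$ is uniformly bounded on each $X^s$, $s\ge0$.

\begin{prop}\label{resolvent}
The operator $\cA_0$ has no spectrum on $i\R$, and
\[
\|(i\tau-\cA_0)^{-1}\|_{X^0\to X^0}\le C(1+|\tau|)^{12},\qquad\tau\in\R .
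\]
If $\sigma>0$ and the geometric control condition holds, this resolvent is bounded uniformly in $\tau$.
\end{prop}

\begin{proof}
\textbf{Step 1. Bounded frequencies.} Suppose that $\cA_0W=i\tau W$ with $\tau\ne0$. Then $W$ is smooth. By \eqref{diss}, $\cB G_0w=0$, and so $G_0w=0$ in $\omega$ by \eqref{obsB}. The equations $i\tau\zeta=G_0w$ and $i\tau w=-K_0\zeta$ give $\zeta=w=0$ in $\omega$. By Proposition \ref{UCP}, $W=0$.

Hence there is no imaginary spectrum. By continuity and complex conjugation, it remains to consider large $\tau>0$.

\smallskip
\noindent\textbf{Step 2. Reduction to Fourier multipliers.} Let $(i\tau-\cA_0)W=f$, and set
\[
\theta=\|f\|_0+\big(\|f\|_0\|W\|_0\big)^{1/2}+\tau^{-7}\|W\|_0,\qquad p=-\Pi\cD G_0w .
\]
By \eqref{diss}, $\|\cB G_0w\|_{L^2}+\|p\|_{L^2}\le C\theta$. Since $i\tau\zeta=G_0w+f_1$, \eqref{obsB} gives
\begin{equation}\label{obszeta}
\|\chi^2\zeta\|_{H^{-\kappa}}\le C\theta/\tau .
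\end{equation}
By \eqref{G0}, the system reads
\[
i\tau\zeta-|D|w=f_1+Rw,\qquad i\tau w+K_0\zeta=f_2+p .
\]
It implies $\tau\|W\|_{-(j+1)m}\le C(\|W\|_{-jm}+\theta)$ for $0\le j\le6$. Therefore $\|Rw\|_{H^1}\le C\|W\|_{-7m}\le C\theta$.

Put $\Omega(s)=(gs+\sigma s^3)^{1/2}$ and $u_\pm=K_0^{1/2}\zeta\pm i|D|^{1/2}w$. Then $\|W\|_0\simeq\|u_+\|_{L^2}+\|u_-\|_{L^2}$. As only frequencies $|\xi|\ge1$ occur, we obtain
\begin{equation}\label{diag}
\big(\tau\pm\Omega(|D|)\big)u_\pm=|D|^{1/2}h_\pm,\qquad\|h_\pm\|_{L^2}\le C\theta .
\end{equation}

\smallskip
\noindent\textbf{Step 3. Nonresonant modes.} Define $\lambda$ by $\Omega(\lambda)=\tau$, so that $\tau\simeq\lambda^m$. Let $\rho$ be as in Corollary \ref{window}, and let $E$ be the projection on the frequencies $||\xi|-\lambda|\le\rho$.

Consider the plus sign for all $\xi$, and the minus sign outside this window. Then $|\tau\pm\Omega(|\xi|)|$ is at least $c\lambda^m$ for $|\xi|\le\lambda/2$, at least $c\rho\lambda^{m-1}$ for $\lambda/2\le|\xi|\le2\lambda$, and at least $c|\xi|^m$ for $|\xi|\ge2\lambda$. In all three regions,
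\[
\Big(1+\frac\lambda{|\xi|}\Big)\frac{|\xi|^{1/2}}{|\tau\pm\Omega(|\xi|)|}\le C\lambda^\kappa\rho^{-1}.
\]
Thus \eqref{diag} yields
\begin{equation}\label{off}
\|(1+\lambda|D|^{-1})u_+\|_{L^2}+\|(1+\lambda|D|^{-1})(1-E)u_-\|_{L^2}\le C\lambda^\kappa\rho^{-1}\theta .
\end{equation}

\smallskip
\noindent\textbf{Step 4. Resonant modes.} Let $v=\frac12K_0^{-1/2}Eu_-$. We have $\zeta=\frac12K_0^{-1/2}(u_++u_-)$, and $K_0^{-1/2}$ has order $\kappa-1$. So \eqref{off} gives $\|\zeta-v\|_{L^2}\le C\lambda^{2\kappa-1}\rho^{-1}\theta$. By \eqref{win} and \eqref{obszeta},
\[
\|Eu_-\|_{L^2}\le C\lambda^{1-\kappa}\|v\|_{L^2}\le C\lambda\big(\|\chi^2\zeta\|_{H^{-\kappa}}+\|\zeta-v\|_{L^2}\big)\le CM\theta,\qquad M:=\lambda^{2\kappa}\rho^{-1}.
\]
Together with \eqref{off}, this shows that $\|W\|_0\le CM\theta$. In all cases $M\le C\tau^6$, so the last term of $\theta$ can be absorbed for large $\tau$. Young's inequality then gives $\|W\|_0\le CM^2\|f\|_0$. If $\sigma>0$ and the geometric control condition holds, $M$ is constant.
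\end{proof}

Let $S(t)$ be a bounded semigroup on a Hilbert space, whose generator $\cA_0$ has no imaginary spectrum. If the resolvent is $O(|\tau|^\alpha)$ on $i\R$, with $\alpha>0$, then $\|S(t)\cA_0^{-1}\|=O(t^{-1/\alpha})$ by the theorem of Borichev and Tomilov \cite{BT}. If the resolvent is bounded on $i\R$, then $\|S(t)\|$ decays exponentially by the theorem of Gearhart and Pr\"uss \cite{Pr}.

\begin{cor}\label{lindecay}
For every $s\ge0$,
\[
\|S(t)W\|_s+\jt^{\gamma s}\|S(t)W\|_0\le C_s\|W\|_s .
\]
Under the hypotheses of Theorem \ref{T2}, there is $\beta>0$ such that $\|S(t)W\|_s\le C_se^{-\beta t}\|W\|_s$ for all $s\geq 0$.
\end{cor}

\begin{proof}
We have $\|S(t)\cA_0^{-k}\|\le\|S(t/k)\cA_0^{-1}\|^k\le C_k\jt^{-k/12}$, and $k/12\ge\gamma km$. Since $S(t)$ commutes with $\cA_0^k$, both assertions follow for $s=km$. The other values of $s$ follow by interpolation.
\end{proof}

\section{The System Linearized at a Decaying Wave}\label{S5}

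Fix an integer $r_1$, large in terms of $r$ and $d$. For $U\in\cE_2$ put
\[
e_k(t)=\sum_{i\le2}\|\partial_t^iU(t)\|_{H^{k+r_1}} .
\]
Throughout this section $U$ need not be a solution. We only assume that
\begin{equation}\label{small}
\jt^4e_1(t)\le\varepsilon_1,\qquad\text{for all }t\ge0,
\end{equation}
where $\varepsilon_1\le\min(1,\varepsilon_0/2)$ is a small constant. It will not depend on the order of the estimates.

\subsection{The good unknown}
Write $G=G(\eta)$ and $Y=V\cdot\nabla$, and define
\[
a=g+\partial_tZ+YZ,\qquad
Q=\frac{(1+|\nabla\eta|^2)I-\nabla\eta\otimes\nabla\eta}{(1+|\nabla\eta|^2)^{3/2}},\qquad
K\zeta=a\zeta-\sigma\dv(Q\nabla\zeta).
\]
For $h=(\dot\eta,\dot\psi)$, Alinhac's good unknown is $\cP h=(\dot\eta,\Pi(\dot\psi-Z\dot\eta))$. For $W=(\zeta,w)$ set
\begin{align*}
\cA W&=\Pi\Big(Gw-\zeta\dv V,\ -K\zeta-\cD\big(Gw-\dv(V\zeta)\big)\Big),\\
L&=\partial_t+\Pi Y-\cA,\qquad\qquad \cC=[L,\cA]=[\partial_t+\Pi Y,\cA].
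\end{align*}
As in \cite{Lannes}, we have
\begin{equation}\label{conj}
\cP\big(\partial_th-DF(U)h\big)=L\,\cP h .
\end{equation}

To check this, let $(\zeta,w)=\cP h$ and $f=\partial_th-DF(U)h$. By \eqref{shape}, the variation of $G(\eta)\psi$ is $q=Gw-\dv(V\zeta)$, so $\partial_t\zeta=q+f_1$. The variation of the last two terms on the left of the second equation of \eqref{WW} is $Y\dot\psi-Zq-ZY\zeta$. Substituting $\dot\psi=w+Z\zeta$, we find, modulo constants,
\[
\partial_tw+Yw+K\zeta+\cD q=f_2-Zf_1 .
\]
These two equations are \eqref{conj}.

\subsection{Operator estimates}

\begin{lem}\label{ops}
Let $N\ge1$ be an integer, $\mu\ge1$ and $0\le\delta\le1$. Suppose that, at a given time, $e_k\le\delta\mu^k$ for $0\le k\le N$. Then at that time, for real $0\le s\le N$,
\begin{gather}
\|(\cA-\cA_0)W\|_{s,\mu}+\|\cC W\|_{s,\mu}\le C_N\delta\|W\|_{s+m,\mu},\qquad
\|\Pi YW\|_{s,\mu}\le C_N\delta\|W\|_{s+1,\mu},\label{op1}\\
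\|\cA W\|_{s,\mu}+\|[\partial_{x_j},\cA]W\|_{s,\mu}\le C_N\|W\|_{s+m,\mu},\label{op2}\\
\|W\|_{s+m,\mu}\le C_N\big(\|\cA W\|_{s,\mu}+\mu^{s+m}\|W\|_0\big).\label{op3}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{tameF} and the choice of $r_1$, the coefficients $V$, $a-g$, $Q-I$, $A(\eta)-A(0)$ and their first time derivatives have $C^{k+d+8}$ norms at most $C_k\delta\mu^k$, for $k\le N$. By Peetre's inequality, multiplication by a function $c(x)$ acts on $\Lambda_\mu^{-s}H^p$, $|p|\le3$, with norm at most
\[
C\sum_\xi|\widehat c(\xi)|\,\langle\xi\rangle^3(1+|\xi|/\mu)^N .
\]
This is $O(\delta)$ when $c$ is one of $V$, $a-g$, $Q-I$, or one of their derivatives occurring below.

A matrix operator maps $X^{s+m}$ to $X^s$ if its diagonal entries have order at most $m$, its upper right entry has order at most $1$, and its lower left entry has order at most $2-2\kappa$. For the entries that contain $G$ we use \eqref{Gbounds}, which gives
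\[
\|\Lambda_\mu^sGw\|_{H^{1-\kappa}}\le\|\Lambda_\mu^{s+m}Gw\|_{H^{-1/2}}\le C\|W\|_{s+m,\mu}.
\]
By \eqref{Gbounds} and Lemma \ref{commG}, the same bound holds for $[\partial_{x_j},G]$. It holds with an extra factor $\delta$ for $G-G_0$, $[\partial_t,G]$ and $[Y,G]$.

The operators $K-K_0$ and $[\partial_t+Y,K]$ are differential operators of order $2-2\kappa$, with coefficients $O(\delta)$. The operator $[Y,\cD]$ has order at most $-\kappa$ and size $O(\delta)$. Indeed, it is the multiplication by $Y(\chi^2)$ if $\kappa=0$, while both $Y\cD$ and $\cD Y$ have order $-1$ if $\kappa=1$. The same argument bounds $[\partial_{x_j},\cD]$. The projections only add to $\cC$ a term containing the constant $(1-\Pi)YW$, which is $O(\delta\|W\|_0)$ after an integration by parts. The Leibniz rule for commutators now gives \eqref{op1} and \eqref{op2}.

Next, apply \eqref{op1} with $N=\mu=1$ and $\delta=\varepsilon_1$. Since $\cA_0$ is an isomorphism, for $\varepsilon_1$ small we get $\|W\|_{s+m}\le C\|\cA W\|_s$ for $0\le s\le1$. This proves \eqref{op3} in that range. If \eqref{op3} holds for $s$, apply it to $\partial_{x_j}W$ and use \eqref{op2}. We find
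\[
\|W\|_{s+1+m,\mu}\le C\big(\|\cA W\|_{s+1,\mu}+\mu\|W\|_{s+m,\mu}+\mu^{s+m}\|W\|_{1,\mu}\big).
\]
By \eqref{young}, this gives \eqref{op3} for $s+1$.
\end{proof}

\subsection{Energy estimates}
For $\varepsilon_1$ small,
\[
(W,W')_t=\int_{\T^d}(\zeta K\zeta'+wGw')\,dx
\]
is an inner product on $X^0$, equivalent to the usual one uniformly in $t$.

\begin{lem}\label{base}
For every $W\in C^1([0,T];\cX)$,
\[
\frac d{dt}(W,W)_t\le C\jt^{-4}\|W\|_0^2+2(LW,W)_t .
\]
\end{lem}

\begin{proof}
The functions $Gw$ and $\dv(V\zeta)$ have mean zero, so the projections play no role. The two terms $\int K\zeta\,Gw$ cancel, and
\begin{align*}
\frac d{dt}(W,W)_t-2(LW,W)_t={}&\int\big(\zeta\,[\partial_t,K]\zeta+w\,[\partial_t,G]w\big)-2\int K\zeta\,\dv(V\zeta)-2\int Gw\,Yw\\
&-2\|\cB Gw\|_{L^2}^2+2\int\cB Gw\cdot\cB\dv(V\zeta).
\end{align*}
The first integral is $O(e_0\|W\|_0^2)$ by \eqref{Gbounds}. So is the second, after an integration by parts. By Lemma \ref{commG}, the third term equals $\int w\,\cG'(A)[A_V]w$, and it obeys the same bound. The last line is at most
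\[
\|\cB\dv(V\zeta)\|_{L^2}^2\le Ce_0^2\|\zeta\|_{H^{1-\kappa}}^2 .
\]
We conclude by \eqref{small}.
\end{proof}

Let $N$ be a positive multiple of $3$, so that $k=N/m$ is an integer. Define $\mu$ by
\begin{equation}\label{mu}
\mu^N=1+\sup_{t\ge0}\jt^4e_N(t).
\end{equation}
By interpolation, $e_j(t)\le\jt^{-4}\mu^j$ for $j\le N$. Thus Lemma \ref{ops} applies with $\delta=\jt^{-4}$.

\begin{prop}\label{energy}
For $W_0\in\cX$ and $f\in\cE_0$, there is a unique $W\in C^1([0,\infty);\cX)$ with $LW=f$ and $W(0)=W_0$. For $N$ and $\mu$ as above,
\begin{equation}\label{high}
\sup_{t\ge0}\|W(t)\|_{N,\mu}\le C_N\Big(\|W_0\|_{N,\mu}+\int_0^\infty\|f(t)\|_{N,\mu}\,dt\Big).
\end{equation}
\end{prop}

\begin{proof}
Define
\[
\langle W,W'\rangle_t=(\cA^kW,\cA^kW')_t+\mu^{2N}(W,W')_t .
\]
We claim that $\langle W,W\rangle_t\simeq\|W\|_{N,\mu}^2$. The upper bound follows from \eqref{op2}. For the lower bound, we iterate \eqref{op3} and then use \eqref{op2} to get
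\[
\|W\|_{N,\mu}\le C\|\cA^kW\|_0+C\sum_{j<k}\mu^{N-jm}\|W\|_{jm,\mu}.
\]
The claim follows from \eqref{young}.

Next,
\[
L\cA^kW=\cA^kLW+\sum_{j<k}\cA^j\,\cC\,\cA^{k-1-j}W .
\]
By \eqref{op1} and \eqref{op2}, the sum has $X^0$ norm at most $C\jt^{-4}\|W\|_{N,\mu}$. This is where it matters that $\cA$ contains the damping: every error term carries a factor that is integrable in time. Lemma \ref{base}, applied to $\cA^kW$ and to $W$, gives
\begin{equation}\label{highdiff}
\frac d{dt}\langle W,W\rangle_t\le C_N\jt^{-4}\langle W,W\rangle_t+2\langle LW,W\rangle_t .
\end{equation}
Gronwall's lemma yields \eqref{high} and uniqueness.

For existence, fix $T$ and consider $LW=\epsilon\Delta W+f$ on $[0,T]$, with $0<\epsilon\le1$. The operator $\cA-\Pi Y$ has order at most $3/2<2$ on every $X^s$, $s\geq0$. Hence Duhamel's formula for the heat semigroup gives a solution in $C^1([0,T];\cX)$. The commutators of $\partial_{x_j}$ with $\cA$, $K$ and $G$ have the same orders as these operators, so that
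\[
|\langle\partial_{x_j}W',W\rangle_t+\langle W',\partial_{x_j}W\rangle_t|\le C\|W'\|_{N,\mu}\|W\|_{N,\mu}.
\]
Taking $W'=\partial_{x_j}W$, we obtain $\langle\Delta W,W\rangle_t\le C\langle W,W\rangle_t$. By \eqref{highdiff}, the solutions are bounded in $C([0,T];X^N)$ for every $N$, uniformly in $\epsilon$. By the equation, so are their time derivatives. Ascoli's theorem lets us pass to the limit $\epsilon\to0$.
\end{proof}

\subsection{Decay and the tame inverse}

\begin{prop}\label{inverse}
There is $\ell_1\in\mathbb N$ with the following property. For $U$ satisfying \eqref{small}, $f\in\cE_1$ and $h_0\in\cX$, the problem
\[
\partial_th-DF(U)h=f,\qquad h(0)=h_0,
\]
has a unique solution $h\in\cE_2$. For every integer $n\ge0$,
\begin{equation}\label{tameinv}
\|h\|_{(n)}\le C_n\Big(\|h_0\|_{H^{n+\ell_1}}+\|f\|_{(n+\ell_1)}+\|U\|_{(n+\ell_1)}\big(\|h_0\|_{H^{\ell_1}}+\|f\|_{(\ell_1)}\big)\Big).
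\end{equation}
\end{prop}

\begin{proof}
By \eqref{conj}, the problem is equivalent to $LW=\widetilde f$, where $W=\cP h$ and $\widetilde f=\cP f$. Proposition \ref{energy} gives a unique solution, and it remains to estimate it.

Choose a multiple $N$ of $3$ with $n+2\le N\le n+4$. Let $\mu$ be given by \eqref{mu}, and put $\nu(t)=\mu+\jt^\gamma$. For $0\le\tau\le t$ we have $\nu(t)\le C(\nu(\tau)+\langle t-\tau\rangle^\gamma)$. Hence Corollary \ref{lindecay} gives
\begin{equation}\label{weighted}
\|S(t-\tau)W'\|_{n,\nu(t)}\le C_n\|W'\|_{n,\nu(\tau)} .
\end{equation}
Write the equation as $\partial_tW=\cA_0W+\mathcal RW+\widetilde f$, with $\mathcal R=\cA-\cA_0-\Pi Y$. Lemma \ref{ops} also applies with $\nu(t)\ge\mu$ in place of $\mu$. Therefore
\[
\|\mathcal RW\|_{n,\nu(t)}\le C\jt^{-4}\|W\|_{n+2,\nu(t)}\le C\jt^{-4}\|W\|_{N,\mu}+C\jt^{-2}\|W\|_{n,\nu(t)} .
\]
The first term on the right carries the loss of derivatives, and it is controlled by \eqref{high}. Duhamel's formula, \eqref{weighted} and Gronwall's lemma now give
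\begin{equation}\label{Wdecay}
\sup_{t\ge0}\|W(t)\|_{n,\nu(t)}\le C_n\Big(\|W(0)\|_{N,\mu}+\int_0^\infty\|\widetilde f(t)\|_{N,\nu(t)}\,dt\Big).
\end{equation}

Recall that
\[
\|\widetilde f\|_{N,\nu(t)}\simeq\|\widetilde f\|_N+\jt^{\gamma N}\|\widetilde f\|_0+\mu^N\|\widetilde f\|_0 .
\]
By \eqref{trade}, $\mu^N\le1+C\|U\|_{(N+r_1+72)}$, and the time integral costs at most $36$ further units in the grading. So \eqref{Wdecay} is an estimate of the form \eqref{tameinv} for $W$, in the norms of $\cE_0$.

By \eqref{tameF}, the operators $\cP$ and $\cP^{-1}$ satisfy tame estimates with a fixed loss, so the same bound holds for $h$ in $\cE_0$. Finally, we use \eqref{tameF} in the identities
\[
\partial_th=DF(U)h+f,\qquad\partial_t^2h=DF(U)\partial_th+D^2F(U)[\partial_tU,h]+\partial_tf ,
\]
placing the time weight on the factor that contains $h$. This bounds the two time derivatives, again with a loss independent of $n$.
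\end{proof}

\section{Stabilization of the Water-Wave System}\label{S6}

\begin{proof}[Proof of Theorem \ref{T1}]
\textbf{Step 1. Existence.} By \eqref{trade}, condition \eqref{small} holds in an open neighbourhood $\mathcal O$ of $0$ in $\cE_2$. Define
\[
\Phi:\mathcal O\to\cE_1\times\cX,\qquad\Phi(U)=\big(\partial_tU-F(U),\ U(0)\big).
\]
In each term on the right of \eqref{tameF}, the weight $\jt^{\gamma n}$ can be placed on one factor by means of \eqref{trade}. With the chain rule and Taylor's formula, this shows that $\Phi$ is smooth tame.

By Proposition \ref{inverse}, $D\Phi(U)$ is bijective for $U\in\mathcal O$, and the family of inverses satisfies a tame estimate. This family is continuous, by \eqref{tameinv} and the identity
\[
D\Phi(U')^{-1}-D\Phi(U)^{-1}=D\Phi(U')^{-1}\big(D\Phi(U)-D\Phi(U')\big)D\Phi(U)^{-1}.
\]
Since $\Phi(0)=0$, Theorem \ref{NM} gives a smooth tame inverse of $\Phi$ near $0$.

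Every neighbourhood of $0$ in $\cX$ contains a set $\{\|U_0\|_{H^\ell}\le\varepsilon\}$. On such a set, $\Psi(U_0)=\Phi^{-1}(0,U_0)\in\mathcal O$ is a global solution with initial state $U_0$. For some $\ell_2$ and all $n$, it satisfies
\begin{equation}\label{Psi}
\|\Psi(U_0)\|_{(n)}\le C_n\big(1+\|U_0\|_{H^{n+\ell_2}}\big).
\end{equation}

\smallskip
\noindent\textbf{Step 2. Decay.} We may assume $\ell\ge\ell_1+\ell_2$ and $\varepsilon\le1$. The function $D\Psi(U_0)h_0$ is the solution given by Proposition \ref{inverse} for $U=\Psi(U_0)$ and $f=0$. By \eqref{tameinv} and \eqref{Psi},
\begin{equation}\label{DPsi}
\|D\Psi(U_0)h_0\|_{(n)}\le C_n\big(\|h_0\|_{H^{n+\ell}}+\|U_0\|_{H^{n+\ell}}\|h_0\|_{H^\ell}\big).
\end{equation}
Integrating along the segment from $0$ to $U_0$, we get $\|\Psi(U_0)\|_{(n)}\le C_n\|U_0\|_{H^{n+\ell}}$. This implies \eqref{decay}.

\smallskip
\noindent\textbf{Step 3. Uniqueness.} Let $U=\Psi(U_0)$, and let $U'\in C^1([0,T];\cX)$ be a solution that agrees with $U$ up to a time $t_0<T$. Shortly after $t_0$ we still have $\|U'\|_{H^r}\le\varepsilon_0$. Put $h=U'-U$ and $W=\cP h$. By \eqref{conj}, Taylor's formula and \eqref{tameF},
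\[
\|LW\|_0\le C\|h\|_{H^{r+1}}^2\le C\|W\|_{r+1}^2\le C\|W\|_0\|W\|_{2r+2}.
\]
The last factor is bounded on $[0,T]$. Lemma \ref{base} and Gronwall's lemma give $W=0$ shortly after $t_0$. Hence $U'=U$ on $[0,T]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $s\ge r$ be an integer. By Taylor's formula and \eqref{tameF},
\[
\|F(U)-\cA_0U\|_s\le C\|U\|_{H^{s+r+1}}\|U\|_{H^r}\le C\|U\|_{H^{s+r+1}}\|U\|_s .
\]
Duhamel's formula and Corollary \ref{lindecay} give
\[
e^{\beta t}\|U(t)\|_s\le C_s\|U_0\|_s+C_s\int_0^t\|U(\tau)\|_{H^{s+r+1}}\,e^{\beta\tau}\|U(\tau)\|_s\,d\tau .
\]
By \eqref{trade} and Step 2 above,
\[
\int_0^\infty\|U(\tau)\|_{H^{s+r+1}}\,d\tau\le C\|U\|_{(s+r+37)}\le C_s\|U_0\|_{H^{s+\ell'}},\qquad\ell'=\ell+r+37 .
\]
Gronwall's lemma gives the result, with $\alpha_s(y)=C_se^{C_sy}$.
\end{proof}

\begin{rem}
By \eqref{DPsi}, the map $\Psi$ is Lipschitz from bounded subsets of $H^{n+\ell}$ to the norm $\|\cdot\|_{(n)}$. By density, for $n\ge r$, mean-zero data in $H^{n+\ell}$ with $\|U_0\|_{H^\ell}\le\varepsilon$ also generate global solutions in $C^1([0,\infty);H^n)$ that satisfy \eqref{decay}.
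\end{rem}

\begin{rem}\label{sharp}
Let $\sigma=0$. Then no estimate $\|U(t)\|_0\le Ce^{-\beta t}\|U_0\|_s$ with $\beta>0$ holds on a neighbourhood of $0$ in $\cX$. Indeed, differentiating $\Psi$ at $0$ would give the same estimate for $S(t)$. Let $W$ be a plane wave of frequency $|\xi|=\lambda$ with $\|W\|_0=1$ and $u_+=0$, in the notation of Section \ref{S4}. Since $\cD G_0$ has order $-1$ and $R$ is smoothing, $\|(\cA_0-i\Omega(\lambda))W\|_0\le C/\lambda$. Hence $\|S(t)W\|_0\ge1/2$ at $t=c\lambda$, while $\|W\|_s\le C\lambda^s$. This is a contradiction for large $\lambda$.
\end{rem}

\appendix
\section{}

\begin{proof}[Proof of Lemma \ref{elliptic}]
For smooth data the solution is smooth, by elliptic regularity. For $k=0$, the bound on $\nabla\phi$ is the Lax--Milgram estimate. The bound on $q$ follows from the identity $\int q\,\varphi|_{z=0}=\int_\Sigma(A\nabla\phi+J)\cdot\nabla\varphi$, valid for $\varphi\in H^1(\Sigma)$.

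Assume the result for $k-1$. The function $\partial_{x_j}\phi$ solves \eqref{BVP} with data $\partial_{x_j}f$ and $J_j=\partial_{x_j}J+(\partial_{x_j}A)\nabla\phi$, and its flux is $\partial_{x_j}q$. By the Leibniz rule,
\[
|J_j|_{k-1,\mu}\le C\big(|J|_{k,\mu}+\mu|\nabla\phi|_{k-1,\mu}\big).
\]
The induction hypothesis thus gives the required bounds for $\mu|\nabla\phi|_{k-1,\mu}$, for $|\nabla\partial_{x_j}\phi|_{k-1,\mu}$ and for $q$.

It remains to bound $|\partial_z^2\phi|_{k-1,\mu}$. The equation expresses $A_{zz}\partial_z^2\phi$ in terms of $\dv J$, $(\dv A)\cdot\nabla\phi$ and the functions $\nabla\partial_{x_j}\phi$. Since $\|1/A_{zz}\|_{C^j}\le C\mu^j$ for $j\le k$, the result follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Etame}]
Let $B$ be the Banach space of $C^j$ functions from $[0,\infty)$ to $H_0^0\times H_0^0$ that are bounded together with their first $j$ derivatives. Choose $\varphi\in C_c^\infty((-1,1))$ with $\sum_{k\ge0}\varphi(y-k)^2=1$ for $y\ge0$, and put
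\[
T_k=\varphi\big(\log(\Lambda+\jt^\gamma)-k\big).
\]
The multipliers $T_k$ and their first two time derivatives are uniformly bounded. They are supported where $\Lambda+\jt^\gamma\simeq e^k$. Hence
\[
\sum_ke^{nk}\|T_kU\|_B\le C_n\|U\|_{(n+1)},\qquad
\Big\|\sum_kT_kf_k\Big\|_{(n)}\le C_n\sum_ke^{nk}\|f_k\|_B .
\]
The maps $U\mapsto(T_kU)_k$ and $(f_k)_k\mapsto\sum_kT_kf_k$ are therefore tame, and their composition is the identity of $\cE_j$.
\end{proof}

\end{document}
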